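\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{problem}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{A canonical surface of degree $45$ in $3$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A minimal complex surface $S$ of general type with $p_g=4$ and birational canonical map is the minimal model of a distinguished surface $\Sigma\subset\PP^3$, its canonical image. Its size is measured by the volume $K_S^2$ and by the \emph{canonical degree} $\deg\Sigma$. The Bogomolov--Miyaoka--Yau inequality bounds both:
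\begin{equation}\label{bound}
\deg \Sigma\ \le\ K_S^2\ \le\ 9\chi(\hol_S)=9(5-q)\ \le\ 45 .
\end{equation}
Enriques asked how large such surfaces can be, and expected the bound $24$ (\cite{En}, Chapter VIII). For the degree, his question is the first case of Question 1.2 in \cite{Ca2}.

\begin{problem}\label{problem}
What is the maximal canonical degree of a surface with $p_g=4$?
\end{problem}

The degrees from $5$ to $10$ were obtained by Ciliberto \cite{Ci}, and those from $11$ to $28$ by Catanese \cite{Ca1}; see \cite{Ca2} for the history, including the earlier examples of Burniat. Larger volumes came at the price of base loci. Liedtke \cite{Li} reached $K^2=31$, with canonical degree $12$. Bauer and Catanese \cite{BC} reached the maximal volume $K^2=45$, but their canonical system has a fixed curve and their canonical degree is $19$. The record for the degree reported in \cite{Ca2} is $28$, and we know of no later improvement.

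We solve Problem \ref{problem} by showing that all the inequalities in \eqref{bound} can be equalities at once.

\medskip
{\bf Main Theorem.} {\em There is a smooth minimal complex surface $S$ of general type with $p_g=4$, $q=0$ and $K_S^2=45$, such that $|K_S|$ has no base points and the canonical map is a finite birational morphism onto a surface of degree $45$ in $\PP^3$. Hence the maximal canonical degree for $p_g=4$ is exactly $45$.}
\medskip

By Yau's theorem \cite{Ya}, $S$ is a quotient of the complex ball; in particular it is rigid. The theorem concerns the maximum, and we do not decide which intermediate degrees occur.

Our surface is an \'etale, non-Galois cover of degree $5$ of a fake projective plane. The latter arises by Mumford's $2$-adic method \cite{Mu} from a group found by Cartwright, Mantero, Steger and Zappa \cite{CMSZ}, and was studied in \cite{IK} and \cite{KO}. Covers of fake projective planes have already been used for another extremal problem, that of a canonical \emph{map} of degree $36$ when $p_g=3$ (\cite{LY}, \cite{Ri}).

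The $2$-adic construction provides a degeneration of $S$ to a union of five rational surfaces in characteristic $2$, on which canonical forms can be written down by hand. The link between such forms and harmonic functions on a building is classical (cf.\ \cite{SS}), and special fibres of this kind were used by Fakhruddin \cite{Fa} to compute the cohomology of line bundles. In our case the canonical system of the special fibre has three base points. We show that they do not lift to characteristic $0$, and then that the canonical map has degree at most $2$. Since this degree divides $45$, it equals $1$.

Section 2 recalls the uniformization and describes canonical forms on the special fibre. Section 3 contains the construction. In Section 4 a symmetry of order $3$ is used to find the canonical forms, and Section 5 treats the canonical map. No step requires a computer.

\section{Dyadic uniformization}

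Let $k$ be an algebraic closure of $\F_2$ and $R$ its ring of Witt vectors. Put $L=\Z_2^3$ and $V=L/2L$, and let $\PP(V)$ be the plane of lines in $V$. We identify its seven rational points with the nonzero vectors $p\in V$, and its seven rational lines with the nonzero linear forms $\ell$. A \emph{flag} is a pair $(p,\ell)$ with $\ell(p)=0$.

Let $Y$ be the blow up of $\PP(V)_k$ in the seven points. Let $D\subset Y$ be the sum of the exceptional curves $E_p$ and of the strict transforms of the seven lines. The $21$ nodes of $D$ correspond to the flags, and we call them flags too.

The Bruhat--Tits building $\B$ of $PGL_3(\Q_2)$ is a contractible $2$-dimensional simplicial complex, whose vertices are the homothety classes of lattices in $\Q_2^3$. The neighbours of $[L]$ are the $[L']$ with $2L\subsetneq L'\subsetneq L$. They correspond, via $L'/2L$, to the rational points and lines of $\PP(V)$, and the triangles at $[L]$ correspond to the flags. We use the following result (\cite{Mu}, \S1, based on \cite{Ku} and \cite{Mus}).

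\begin{theo}\label{mumford}
Let $\Gamma\subset PGL_3(\Q_2)$ be discrete and torsion free, with $N<\infty$ orbits on the vertices of $\B$, and set $\Delta=\Gamma\backslash\B$. The quotient of Drinfeld's formal scheme by $\Gamma$ is the completion of a regular, flat, projective $\Z_2$-scheme. Its base change $\X$ to $R$ has the following properties.

1) The generic fibre $X$ is a smooth, geometrically connected surface with $K_X$ ample, $K_X^2=9N$, $\chi(\hol_X)=N$ and $q(X)=0$.

2) The special fibre $X_0$ is reduced, with normal crossings and dual complex $\Delta$. Its normalization consists of one copy $Y_v$ of $Y$ for each vertex $v$ of $\Delta$. The double curves correspond to the edges, and their preimage in $Y_v$ is $D$, whose components match the edges at $v$ as above.

3) The triple points correspond to the triangles. At each of them the completed local ring of $\X$ is $R[[u_1,u_2,u_3]]/(u_1u_2u_3-2)$, with coordinates $u_i$ defined over $\Z_2$.
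\end{theo}

The construction is functorial: the normalizer of $\Gamma$ acts on $\X$, and subgroups of finite index give \'etale covers.

Let $\omega$ be the relative dualizing sheaf of $\X$. It restricts to $K_X$ on $X$, and pulls back to $K_Y+D$ on each $Y_v$. At a triple point we trivialize it by $\frac{du_1}{u_1}\wedge\frac{du_2}{u_2}$. The \emph{value} of a section of $\omega|_{X_0}$ there is then its double residue, computed on any of the three branches. Signs play no role in characteristic $2$.

Choose coordinates $x=(x_0,x_1,x_2)$ on $V$ and put $x^{(2)}=(x_0^2,x_1^2,x_2^2)$. For a $3\times3$ matrix $M=(M_{ij})_{0\le i,j\le2}$ over $k$, define
\begin{gather*}
F_M=\det(x,x^{(2)},Mx)=\sum_{j\in\Z/3}x_{j+1}x_{j+2}(x_{j+1}+x_{j+2})\,(Mx)_j,\\
\eta_M=\frac{F_M}{\prod_\ell \ell(x)}\sum_{j\in\Z/3}x_j\,dx_{j+1}\wedge dx_{j+2}.
\end{gather*}
These definitions are compatible with changes of basis over $\F_2$.

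\begin{lemma}\label{forms}
The line bundle $K_Y+D$ has degree $1$ on each component of $D$. Each of its sections equals $\eta_M$ for a matrix $M$ which is unique modulo scalar matrices. The value of $\eta_M$ at the flag $(p,\ell)$ is $\ell(Mp)$.
\end{lemma}

\begin{proof}
If $H$ is the class of a line, then $K_Y+D\equiv4H-\sum E_p$. This gives the degrees, and identifies the sections with the quartics through the seven points. The four rational lines missing a given point cover the other six points. So the seven conditions are independent, and $h^0(K_Y+D)=8$. Each $F_M$ vanishes at the rational points.

Choose the basis so that $p=(1,0,0)$ and $\ell=x_2$, and write $x=(1,u,uw)$. Then $E_p=\{u=0\}$, the line is $\{w=0\}$, and
$$F_M/u=u^2w(1+w)(Mx)_0+w(1+uw)(Mx)_1+(1+u)(Mx)_2 .$$
The product of the seven linear forms is $u^3w$ times a unit. Hence $\eta_M=\varepsilon\cdot(F_M/u)\,\frac{du}{u}\wedge\frac{dw}{w}$ with $\varepsilon(0,0)=1$. Modulo $(u,w)^3$ we have
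\begin{equation}\label{taylor}
F_M/u\equiv M_{20}+(M_{20}+M_{21})u+M_{10}w+M_{21}u^2+(M_{11}+M_{22})uw .
\end{equation}
So the value at the flag is $M_{20}=\ell(Mp)$. If all values vanish, then the seven points are eigenvectors of $M$, and $M$ is scalar. Since scalar matrices give $F_M=0$, the $\eta_M$ form a space of dimension $8$.
\end{proof}

\begin{definition}
A $k$-valued function on the triangles of $\Delta$ is \emph{harmonic} if its three values around each edge add up to $0$. We write $\mathcal H(\Delta)$ for the space of harmonic functions.
\end{definition}

\begin{prop}\label{lift}
Restriction and evaluation at the triple points give injective maps
$$H^0(\X,\omega)\otimes_R k\longrightarrow H^0(X_0,\omega|_{X_0})\longrightarrow\mathcal H(\Delta).$$
If $\dim\mathcal H(\Delta)=N-1$, both are isomorphisms.
\end{prop}

\begin{proof}
The first map is injective by flatness. The three vectors on a rational line add up to $0$, and so do the three linear forms vanishing at a rational point. By Lemma \ref{forms}, the values of a section therefore form a harmonic function, and they determine the section. Finally, $H^0(\X,\omega)$ is free of rank $p_g(X)=N-1$.
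\end{proof}

The next lemma reads off the leading terms of a section at a triple point $\xi$. The three coordinate axes at $\xi$ correspond to the sides of the triangle $\xi$, and the three branches of $X_0$ correspond to its corners.

\begin{lemma}\label{local}
Let $s$ be a section of $\omega|_{X_0}$ vanishing at $\xi$, and let $\mm$ be the maximal ideal at $\xi$.

1) We have $s\equiv\sum c_iu_i \pmod{\mm^2}$, where $c_i$ is the common value of $s$ at the two other triple points of the double curve given by the $u_i$-axis.

2) If $c_1=c_2=c_3=0$, then
$$s\equiv\kappa_1u_2u_3+\kappa_2u_1u_3+\kappa_3u_1u_2\pmod{\mm^3},$$
with coefficients as follows. Suppose that on the branch $u_i=0$ the section is $\eta_M$ and $\xi$ is the flag $(p,\ell)$. Then $Mp=\theta p$ for some $\theta\in k$, and $\kappa_i=\tr M+\theta$.
\end{lemma}

\begin{proof}
On a branch, the two surviving $u_i$ agree with the coordinates $u,w$ of \eqref{taylor} up to order and up to units. These units are defined over $\F_2$, so they have constant term $1$. We may therefore read the leading terms from \eqref{taylor}, where now $M_{20}=0$.

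The linear coefficients are $M_{21}$ and $M_{10}$. These are the values at the other flags on the line and on $E_p$ respectively, which proves 1). If both vanish, then $Mp=M_{00}\,p$, and the leading term is $(M_{11}+M_{22})uw=(\tr M+M_{00})uw$. This proves 2).
\end{proof}

\section{The construction}

Let $m\in\Z_2$ be the root of $2m^2-m+2=0$ which has valuation $1$. Set
\begin{gather*}
t=\begin{pmatrix}-1&1&-1\\-1&0&m\\0&0&1\end{pmatrix},\qquad
a_0=\begin{pmatrix}0&0&m\\1&0&1\\0&1&-m\end{pmatrix},\\
b_0=\begin{pmatrix}1&-m&0\\0&-m&-1\\0&0&-1\end{pmatrix},\qquad
c=\begin{pmatrix}-1&1&-1-\frac m2\\-1&0&m-1\\0&0&m\end{pmatrix}.
\end{gather*}
Then $t^3=I$, $tc=ct$, and $a_0,b_0,c$ have determinant $m$. For $j\in\Z/3$ put $a_j=t^ja_0t^{-j}$ and $b_j=t^jb_0t^{-j}$. Explicitly, $a_1$, $a_2$ and $b_1$ are
$$
\begin{pmatrix}-1&0&0\\m&-m&0\\1&-1&1\end{pmatrix},\quad
\begin{pmatrix}1-m&-1&0\\-m&-1&m\\-1&0&0\end{pmatrix},\quad
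\begin{pmatrix}0&1&-m\\m&1-m&m^2-m\\0&0&-1\end{pmatrix}.
$$
Multiplying out gives $a_0a_1b_0=b_1b_0c=a_0a_2a_1=mI$. After conjugating by $t$ we obtain seven relations in $PGL_3(\Q_2)$:
\begin{equation}\label{rel}
a_ja_{j+1}b_j=1,\qquad b_jb_{j-1}c=1\qquad(j\in\Z/3),\qquad a_0a_2a_1=1 .
\end{equation}
Let $G\subset PGL_3(\Q_2)$ be generated by the $a_j$, the $b_j$ and $c$.

\begin{rem}
In the notation of \cite{KO}, \S2, we have $m=\lambda/2$, $t=\tau^{-1}$ and $a_0=\rho\tau^{-1}$, and $G$ is one of the two torsion free groups of \cite{CMSZ} studied there. Proposition \ref{group} below is thus due to \cite{CMSZ}. We prove it in order to fix the labelling of the flags.
\end{rem}

From now on we use the basis $e_0=(1,0,1)$, $e_1=(0,1,1)$, $e_2=(0,0,1)$ of $V$, with dual coordinates $x_0,x_1,x_2$. The reduction of $t$ is the cyclic permutation $T\colon e_j\mapsto e_{j+1}$. Each generator $g$ has rank $2$ modulo $2$, with kernel $p(g)$ and image $\{\ell(g)=0\}$ as follows:
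$$
\begin{array}{|c|c|c|c|}
\hline
g&a_j&b_j&c\\ \hline
p(g)&e_j&e_{j+1}+e_{j+2}&e_0+e_1+e_2\\
\ell(g)&x_j&x_j+x_{j-1}&x_0+x_1+x_2\\ \hline
\end{array}
$$
The vertex $[gL]$ corresponds to the line $\ell(g)$, and $[g^{-1}L]$ to the point $p(g)$.

\begin{prop}\label{group}
The relations \eqref{rel} give a presentation of $G$. The group $G$ is discrete and torsion free, and it acts freely on $\B$ and transitively on the vertices.
\end{prop}

\begin{proof}
Let $G'$ be the abstract group defined by \eqref{rel}. Its presentation complex has one vertex, seven edges and seven triangles. The universal cover $\B'$ of this complex has vertex set $G'$, and $g\mapsto[gL]$ extends to an equivariant map $\B'\to\B$.

By the table, the $14$ edges at the vertex $1$ map bijectively to the $14$ edges at $[L]$. The $21$ corners at this vertex correspond to the $21$ distinct pairs $(g,h)$ which are cyclically consecutive in a relation, and they map bijectively to the flags $(p(g),\ell(h))$. So the map is an isomorphism on links, hence a covering. As $\B$ is simply connected, it is an isomorphism. Thus $G'\cong G$ acts freely on $\B$ and transitively on the vertices, and is discrete. A group acting freely on a contractible complex of finite dimension is torsion free.
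\end{proof}

We let $G$ act on the right on the set $\{0,1,2,P,Q\}=\Z/3\cup\{P,Q\}$ by the cycles
\begin{equation}\label{perm}
a_j\mapsto(j,\,P,\,Q,\,j-1,\,j+1),\quad b_j\mapsto(j,\,P,\,j-1,\,j+1,\,Q),\quad c\mapsto(0,2,1).
\end{equation}
By the symmetry in $j$, only three of the relations \eqref{rel} need to be checked. Composing from left to right, the following products are indeed trivial:
\begin{align*}
a_0a_1b_0&\mapsto(0,P,Q,2,1)(1,P,Q,0,2)(0,P,2,1,Q),\\
b_1b_0c&\mapsto(1,P,0,2,Q)(0,P,2,1,Q)(0,2,1),\\
a_0a_2a_1&\mapsto(0,P,Q,2,1)(2,P,Q,1,0)(1,P,Q,0,2).
\end{align*}
The action is transitive.

\begin{definition}
Let $\Gamma\subset G$ be the stabilizer of $P$, and let $\Delta$, $\X$, $X$, $X_0$ be as in Theorem \ref{mumford}. Let $S$ be the complex surface obtained from $X$ through an embedding of the fraction field of $R$ into $\C$.
\end{definition}

Here $N=5$. So $K_S$ is ample, $K_S^2=45$, $q(S)=0$ and $p_g(S)=4$.

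The complex $\Delta$ has vertices $0,1,2,P,Q$, and an edge $(v,g)$ from $v$ to $vg$ for each vertex $v$ and generator $g$. Its $35$ triangles are the closed paths which start at a vertex $v$ and are labelled as follows:
$$A_j(v):\ a_j\,a_{j+1}\,b_j,\qquad B_j(v):\ b_j\,b_{j-1}\,c,\qquad C_j(v):\ a_j\,a_{j-1}\,a_{j+1}.$$
The only identifications are those generated by $C_j(v)=C_{j-1}(va_j)$. The triangles around the edges are
\begin{equation}\label{edges}
\begin{array}{ll}
(v,a_j):&A_j(v),\quad A_{j-1}(va_{j-1}^{-1}),\quad C_j(v);\\[2pt]
(v,b_j):&A_j(vb_j),\quad B_j(v),\quad B_{j+1}(vb_{j+1}^{-1});\\[2pt]
(vc^{-1},c):&B_0(v),\quad B_1(v),\quad B_2(v).
\end{array}
\end{equation}
We identify $Y_v$ with $Y$ by means of any $g\in G$ with $Pg=v$. A corner at $v$ with incoming label $g$ and outgoing label $h$ is then the flag $(p(g),\ell(h))$ of $Y_v$.

\section{The symmetry and the canonical forms}

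Put $P+1=P$ and $Q+1=Q$. The formulae \eqref{perm} are unchanged if we add $1$ to all indices and all vertices. Hence $t$ normalizes $\Gamma$ and induces an automorphism $\tau$ of $\X$ of order $3$. It maps $Y_v$ to $Y_{v+1}$ by $T$, and it maps $A_j(v)$ to $A_{j+1}(v+1)$; likewise for $B$ and $C$.

The space $\mathcal H(\Delta)$ is the direct sum of the eigenspaces $f\circ\tau=\lambda f$, where $\lambda^3=1$. An eigenfunction $f$ is determined by
$$\alpha_v=f(A_0(v)),\qquad\beta_v=f(B_0(v)),\qquad\gamma_v=f(C_0(v)),$$
since $f(A_j(v))=\lambda^j\alpha_{v-j}$, and likewise for $B$ and $C$.

\begin{prop}\label{basis}
The space $\mathcal H(\Delta)$ has dimension $4$. The eigenspace for $\lambda=1$ consists of the functions in the left table, with $\mu,\nu\in k$. For each of the two values $\lambda\ne1$, the eigenspace is spanned by the function in the right table.
$$
\begin{array}{|c|ccccc|}
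\hline
v&0&1&2&P&Q\\ \hline
\alpha_v&\nu&0&\mu&\mu&\nu\\
\beta_v&\mu&\nu&\mu+\nu&0&0\\
\gamma_v&\mu+\nu&\nu&\mu&\mu+\nu&\mu+\nu\\ \hline
\end{array}
\qquad
\begin{array}{|c|ccccc|}
\hline
v&0&1&2&P&Q\\ \hline
\alpha_v&1&0&0&1&0\\
\beta_v&\lambda^2&1&0&1&\lambda^2\\
\gamma_v&1&0&0&\lambda&\lambda^2\\ \hline
\end{array}
$$
\end{prop}

\begin{proof}
The identifications $C_0(v)=C_2(va_0)$ amount to
$$\gamma_P=\lambda\gamma_0,\qquad\gamma_Q=\lambda^2\gamma_0,\qquad(1+\lambda)\gamma_1=(1+\lambda)\gamma_2=0 .$$
By \eqref{edges}, harmonicity at the edges $(v,a_0)$ and $(v,b_0)$, for $v=0,1,2,P,Q$, gives respectively the two columns
\begin{align*}
\gamma_0&=\alpha_0+\lambda^2\alpha_2,&\alpha_P&=\beta_0+\lambda\beta_P,\\
\gamma_1&=\alpha_1+\lambda^2\alpha_Q,&\alpha_Q&=\beta_1+\lambda\beta_Q,\\
\gamma_2&=\alpha_2+\lambda^2\alpha_1,&\alpha_1&=(1+\lambda)\beta_2,\\
\gamma_P&=\alpha_P+\lambda^2\alpha_0,&\alpha_2&=\beta_P+\lambda\beta_0,\\
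\gamma_Q&=\alpha_Q+\lambda^2\alpha_P,&\alpha_0&=\beta_Q+\lambda\beta_1 .
\end{align*}
The edges labelled $c$ give
$$\beta_0+\lambda\beta_2+\lambda^2\beta_1=0,\qquad(1+\lambda+\lambda^2)\beta_P=(1+\lambda+\lambda^2)\beta_Q=0 .$$
The conditions at the remaining edges follow by symmetry.

Let $\lambda=1$. Then $\beta_P=\beta_Q=0$ and $\beta_2=\beta_0+\beta_1$. Setting $\beta_0=\mu$ and $\beta_1=\nu$, the second column determines the $\alpha_v$, and then the first determines the $\gamma_v$.

Let $\lambda\neq1$, so that $\gamma_1=\gamma_2=0$. The first four equations of the first column give
$$\alpha_1=\lambda^2\alpha_Q,\quad\alpha_2=\lambda\alpha_Q,\quad\alpha_0=\gamma_0+\alpha_Q,\quad\alpha_P=\gamma_0+\lambda^2\alpha_Q ,$$
and the fifth then gives $\alpha_Q=0$. As $1+\lambda$ and $1+\lambda^2$ are nonzero, the second column determines the $\beta_v$ in terms of $\gamma_0$.

In both cases we obtain the stated values, and these satisfy all the equations.
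\end{proof}

By Proposition \ref{lift}, there is an $R$-basis $s_1,\dots,s_4$ of $H^0(\X,\omega)$ with the following values on $X_0$. The left table gives $\mu s_1+\nu s_2$, and the right table gives $s_3$ and $s_4$, one for each $\lambda\ne1$.

Suppose that a section with values $f$ restricts to $\eta_M$ on $Y_v$. The initial corners of $C_j(v)$, $A_j(v)$ and $B_j(v)$ are the flags
$$(e_{j+1},\,x_j),\qquad(e_{j+1}+e_{j+2},\,x_j),\qquad(e_0+e_1+e_2,\,x_j+x_{j-1}).$$
Lemma \ref{forms} therefore gives
\begin{gather*}
M_{j,j+1}=f(C_j(v)),\qquad M_{j,j-1}=f(A_j(v))+f(C_j(v)),\\
M_{jj}+M_{j-1,j-1}=f(B_j(v))+f(A_j(v))+f(A_{j-1}(v)).
\end{gather*}
Substituting the tables, we obtain the matrices $M=M(v)$ that we need.

\begin{lemma}\label{matrices}
Modulo scalar matrices, the section $\mu s_1+\nu s_2$ has
$$M(0)=\begin{pmatrix}0&\mu+\nu&\mu\\0&0&\mu\\ \nu&\nu&\mu+\nu\end{pmatrix},\qquad
\begin{aligned}M(P)&=\nu T+(\mu+\nu)T^2,\\ M(Q)&=\mu T+(\mu+\nu)T^2,\end{aligned}$$
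while $s_3$ and $s_4$ have
$$M(0)=\begin{pmatrix}0&1&0\\0&1&0\\0&0&\lambda\end{pmatrix}.$$
In all cases $M(j)=\lambda^jT^jM(0)T^{-j}$ for $j\in\Z/3$. \qed
\end{lemma}

\section{The canonical map}

We begin with the pencil spanned by $s_1$ and $s_2$. Let $D_P$ and $D_Q$ be the double curves of $X_0$ given by the loops $(P,c)$ and $(Q,c)$. Let $\xi_j$ be the triple point $A_j(j+1)$. The three points $\xi_j$ form an orbit of $\tau$.

\begin{lemma}\label{pencil}
1) The common zero set of $s_1,s_2$ on $X_0$ is $D_P\cup D_Q\cup\{\xi_0,\xi_1,\xi_2\}$.

2) The subscheme $\{s_1=s_2=0\}$ of $X_0$ is reduced at the generic points of $D_P$ and $D_Q$.

3) The sections $s_3,s_4$ have no common zero on $D_P\cup D_Q$, and they map each of the two curves isomorphically onto $\PP^1$.
\end{lemma}

\begin{proof}
1) We first exclude common zeros on $Y_v\setminus D$, that is, outside the rational lines. Write $\sigma=x_0+x_1+x_2$. For $v=P,Q$ the pencil is $\langle T,T^2\rangle$, and
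\begin{equation}\label{FJ}
F_{T+T^2}=\sigma\,(x_0+x_1)(x_1+x_2)(x_2+x_0)
\end{equation}
vanishes only on rational lines. For $v=0$, Lemma \ref{matrices} shows that $s_1$ and $s_2$ are given by the quartics $x_2(x_1+x_2)\Phi_1$ and $x_1\Phi_2$, where
$$\Phi_1=x_1(x_1+x_2)+x_0\sigma,\qquad\Phi_2=x_1x_2(x_1+x_2)+x_0(x_0+x_1)\sigma .$$
Since $(x_0+x_1)\Phi_1+\Phi_2=x_1(x_1+x_2)\sigma$, their common zeros lie on rational lines. The cases $v=1,2$ follow by applying $\tau$.

On a component of $D$, the sections $s_1,s_2$ are linear forms defined over $\F_2$. Their common zero set is thus empty, a flag, or the whole curve. By Proposition \ref{basis}, the triple points where both vanish are the $\xi_j$, the $B_j(P)$ and the $B_j(Q)$. The last six lie on $D_P\cup D_Q$.

It remains to find the edges all of whose triangles are in this list; we use \eqref{edges}. An edge labelled $a_j$ lies on some $C_j(v)$, which is not in the list. For an edge $(v,b_0)$, the triangle $A_0(vb_0)$ is in the list only if $v=2$, and $B_0(2)$ is not in it. By symmetry no edge labelled $b_j$ qualifies. Among the edges labelled $c$, exactly the two loops qualify.

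2) The two branches of $X_0$ along $D_P$ both lie on $Y_P$. One contains the line $\sigma=0$, and the other contains the exceptional curve $E$ over $(1,1,1)$. At a general point of $D_P$, write $X_0$ formally as $uw=0$ in $3$-space, with $D_P=\{u=w=0\}$. Here $u$ is the normal coordinate to the line and $w$ the normal coordinate to $E$.

A quartic of multiplicity $r$ at $(1,1,1)$ gives a section of $K_Y+D$ vanishing to order $r-1$ along $E$. By \eqref{FJ}, $\eta_{T+T^2}$ vanishes to order $1$ along the line and to order $2$ along $E$. On the other hand,
$$F_T(1+\epsilon,1+\delta,1)=\epsilon^2+\epsilon\delta+\delta^2+\text{higher order terms},$$
so $\eta_T$ vanishes to order $1$ along $E$. Modulo $(u,w)^2$, these two members of the pencil are therefore $gu$ and $g'u+hw$, with $g,h$ units. They generate $(u,w)$ by Nakayama's lemma. The same argument applies to $D_Q$.

3) Each of the two curves passes through three distinct triple points, so it is a smooth rational curve, on which $\omega$ has degree $1$. The values of $s_3$ and $s_4$ at these points are nonzero multiples of $(1,\lambda,\lambda^2)$, for the two different $\lambda\neq1$. Hence $s_3$ and $s_4$ restrict to a basis of the sections of $\hol(1)$.
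\end{proof}

The only possible base points of $\omega$ on $X_0$ are thus the $\xi_j$. They are indeed base points, as $\alpha_1=0$ in both tables. We now examine them in the total space.

\begin{lemma}\label{isolated}
The ring $\hol_{\X,\xi_j}/(s_1,s_2)$ is a discrete valuation ring, in which $s_3$ and $s_4$ both have valuation $2$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $\xi_0=A_0(1)$, which is the triangle
$$1\xrightarrow{\ a_0\ }0\xrightarrow{\ a_1\ }2\xrightarrow{\ b_0\ }1 .$$
Let $u_1,u_2,u_3$ be the coordinates along the corresponding double curves, in this order. They form a regular system of parameters of $\X$ at $\xi_0$, and $2=u_1u_2u_3$ lies in $\mm^3$. So expansions modulo $\mm^3$ can be computed on $X_0$, by Lemma \ref{local}.

The three sides of $\xi_0$ lie also on $C_0(1)$, $C_1(0)$ and $B_0(2)$ respectively. Hence $(c_1,c_2,c_3)=(\gamma_1,\lambda\gamma_2,\beta_2)$. For the pencil this is $(\nu,\mu,\mu+\nu)$, so
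\begin{equation}\label{linear}
s_1\equiv u_2+u_3,\qquad s_2\equiv u_1+u_3\pmod{\mm^2}.
\end{equation}
Therefore the quotient by $(s_1,s_2)$ is a discrete valuation ring. In its completion $u_3$ is a uniformizer, and $u_1\equiv u_2\equiv u_3$ modulo $u_3^2$.

For $s=s_3$ or $s_4$ we have $c_1=c_2=c_3=0$, and part 2) of Lemma \ref{local} applies. The incoming labels at the vertices $j=0,1,2$ are $a_0,b_0,a_1$, which determine the points $p$. By Lemma \ref{matrices} we have $\tr M(0)=1+\lambda$, and the coefficient at the vertex $j$ is $\lambda^j(1+\lambda+\theta_j)$, where $\theta_j$ is the eigenvalue of $M(0)$ on $T^{-j}p$:
$$
\begin{array}{|c|c|c|c|c|}
\hline
j&p&T^{-j}p&\theta_j&\lambda^j(1+\lambda+\theta_j)\\ \hline
0&e_0&e_0&0&\lambda^2\\
1&e_1+e_2&e_0+e_1&1&\lambda^2\\
2&e_1&e_2&\lambda&\lambda^2\\ \hline
\end{array}
$$
Thus $s\equiv\lambda^2(u_1u_2+u_2u_3+u_3u_1)\pmod{\mm^3}$. Modulo $(s_1,s_2)$ its leading term is $3\lambda^2u_3^2=\lambda^2u_3^2\neq0$.
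\end{proof}

The Main Theorem follows from \eqref{bound} and the next result.

\begin{theo}\label{final}
1) The canonical system of $S$ has no base points.

2) The canonical map of $S$ is finite and birational, and its image has degree $45$.
\end{theo}

\begin{proof}
It suffices to prove both statements for $X$.

1) Since $\X$ is proper over $R$, a base point on $X$ would specialize to a base point on $X_0$. By Lemma \ref{pencil} this would be one of the $\xi_j$. But by Lemma \ref{isolated} the ideal $(s_1,s_2,s_3)$ is $\mm$-primary at $\xi_j$, so $\xi_j$ is an isolated point of the base locus in $\X$. Hence there is no base point on $X$.

2) As $K_X$ is ample, the canonical morphism of $X$ is finite. If $d$ is its degree and $\Sigma$ its image, then $d\cdot\deg\Sigma=45$. So $d$ is odd, and it is enough to show that $d\le2$.

Let $\mathcal W\subset\X\times_R\PP^3_R$ be the closure of the graph of
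$$(s_1:s_2:s_3:s_4)\colon\ \X\setminus\{\xi_0,\xi_1,\xi_2\}\longrightarrow\PP^3_R ,$$
and let $\psi\colon\mathcal W\to\PP^3_R$ be the projection. The scheme $\mathcal W$ is integral, its generic fibre is $X$, and $\psi$ is proper. Denote the coordinates on $\PP^3$ by $z_1,\dots,z_4$, and let $\Lambda\subset\PP^3_k$ be the line $z_1=z_2=0$.

By Lemma \ref{isolated}, near $\xi_j$ we can write $s_4=h_1s_1+h_2s_2+h_3s_3$ with regular functions $h_i$. Therefore the fibre of $\mathcal W$ over $\xi_j$ is mapped into the plane $z_4=\sum h_i(\xi_j)z_i$, which meets $\Lambda$ in only one point.

It follows that, for a general closed point $y\in\Lambda$, the scheme $\psi^{-1}(y)$ lies over $X_0\setminus\{\xi_0,\xi_1,\xi_2\}$. It is cut out there by $s_1$, $s_2$ and one general linear combination of $s_3$ and $s_4$. By Lemma \ref{pencil} it consists of exactly two reduced points, one on $D_P$ and one on $D_Q$.

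Consequently $\psi$ is finite over a neighbourhood of $y$, and by Nakayama's lemma $\psi_*\hol_{\mathcal W}$ is generated by two elements near $y$. The generic point of $\Sigma$ is the generic point of $\psi(\mathcal W)$, so it specializes to $y$. The fibre of $\psi_*\hol_{\mathcal W}$ at that point has dimension $d$. Hence $d\le2$, so $d=1$ and $\deg\Sigma=45$.
\end{proof}

For any value of $p_g$, the argument giving \eqref{bound} bounds the canonical degree by $9(p_g+1)$. The covers of $S$ also attain this bound.

\begin{cor}
Let $\Gamma'\subset\Gamma$ have index $n$, and let $S'\to S$ be the corresponding \'etale cover. Then $p_g(S')=5n-1$, and the canonical map of $S'$ is a birational morphism onto a surface of degree $45n=9(p_g(S')+1)$.
\end{cor}

\begin{proof}
The invariants, including $q(S')=0$, come from Theorem \ref{mumford}. The system $|K_{S'}|$ contains the pull back of $|K_S|$, so it has no base points. Moreover the function field of the canonical image $\Sigma'$ contains $\C(S)$. Hence $\C(\Sigma')=\C(S'')$ for an intermediate \'etale cover $S'\to S''\to S$.

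Every holomorphic $2$-form on $S'$ is the product of an element of $\C(\Sigma')$ and a form pulled back from $S$, so it descends to $S''$. Thus $p_g(S'')=p_g(S')$. Both surfaces are regular, so they have the same positive $\chi$, and $S'\to S''$ has degree $1$.
\end{proof}

\end{document}
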